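# Harmonic approximation and the sharp distortion of PI spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheeger's differentiation theorem prevents non-Euclidean PI spaces from embedding biLipschitzly in Hilbert space, but it gives no rate. We determine the rate for every Ahlfors–David regular space with a 2-Poincaré inequality and no Euclidean weak tangent. The $\epsilon$-nets of its balls have Euclidean distortion comparable to $\sqrt{\log(1/\epsilon)}$, the largest possible for a doubling space. We also obtain sharp rates for $L_q$ targets and a polylogarithmic lower bound for every superreflexive target.

## 1. Introduction

A *PI space* is a complete metric space with a doubling measure and a Poincaré inequality. Cheeger [Ch] proved that Lipschitz functions on such spaces are differentiable almost everywhere. He deduced that a PI space embeds biLipschitzly in a Euclidean space only if almost all of its tangents are biLipschitz to Euclidean spaces. Cheeger and Kleiner [CK1] extended the method to targets with the Radon–Nikodým property; see [CES] for recent work in this direction.

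These arguments pass to a limit, so they do not say how badly the finite subsets of the space embed. That question has been answered one family at a time. For Laakso-type graphs, sharp bounds follow by iterating an inequality on four points [GKL, LMN]. For the Heisenberg group, Cheeger, Kleiner and Naor [CKN] obtained a polylogarithmic bound. Sharp bounds were then proved by Austin, Naor and Tessera [ANT] for Hilbert space, and by Lafforgue and Naor [LaN] for uniformly convex targets. Li [Li2] and Ryoo [Ry] treated Carnot groups. Eriksson-Bique and Joutsenlahti [EJ] recently studied slit carpets, which are not PI spaces.

Each of these proofs uses a group law or an explicit recursive structure. Does the Poincaré inequality alone force a rate? If so, does the rate depend on the space? To our knowledge no general rate was known, even for Hilbert targets.

We answer both questions for Ahlfors–David regular (ADR) spaces with a 2-Poincaré inequality. Let $c_Y(M)$ denote the infimal distortion of an embedding of $M$ in $Y$. An *$\epsilon$-net* of a ball $B(x,R)$, $0<R<\operatorname{diam}X$, is a maximal $\epsilon R$-separated subset. A *weak tangent* of $X$ is a complete pointed Gromov–Hausdorff limit of spaces $(X,\rho_i^{-1}d,x_i)$ with $0<\rho_i<\operatorname{diam}X$.

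**Theorem 1.1.** *Let $(X,d,\mu)$ be a complete $s$-ADR space supporting a 2-Poincaré inequality. Suppose that no weak tangent of $X$ is biLipschitz to a Euclidean space; this is automatic if $s\notin\mathbb N$. Let $0<\epsilon\le1/2$ and let $\mathcal N$ be an $\epsilon$-net of any ball.*

*(i) If $2\le q<\infty$, then $c_{L_q}(\mathcal N)\sim(\log(1/\epsilon))^{1/q}$.*

*(ii) If $1<q<2$ and $X$ supports a $q$-Poincaré inequality, then $c_{L_q}(\mathcal N)\sim(\log(1/\epsilon))^{1/2}$.*

*(iii) If $Y_0$ is superreflexive, then $c_{Y_0}(\mathcal N)\gtrsim(\log(1/\epsilon))^{\kappa}$ for some $\kappa=\kappa(X,Y_0)>0$.*

*The implicit constants depend only on $X$ and the target.*

The upper bounds hold in every doubling space [GKL], so the content lies in the lower bounds. The theorem recovers the sharp $L_q$ bounds for nonabelian Carnot groups without using the group law. It also applies to the boundaries of Fuchsian buildings of non-integer dimension [BP] and to the thin Loewner carpets of [CE], for which we know of no earlier rate.

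The assumption on weak tangents is necessary, and we obtain a dichotomy.

**Corollary 1.2.** *Let $X$ be a complete ADR space supporting a 2-Poincaré inequality. Let $D(\epsilon)$ be the infimum of $c_{\ell_2}(\mathcal N)$ over all $\epsilon$-nets of all balls. Then either $D$ is bounded, or $D(\epsilon)\sim\sqrt{\log(1/\epsilon)}$. In the second case $c_{\ell_2}(X,d^{1-t})\gtrsim t^{-1/2}$ for $0<t<1/2$.*

The last bound matches the distortion in Assouad's embedding theorem; see [NN].

### 1.1. Harmonic approximation

Our starting point is an idea of Bate and Wald [BW, Sections 7 and 8], which develops one of Schioppa [Sc]. They replace a Lipschitz map by energy minimisers on nested cubical covers. The energies of the successive differences telescope, so the map is nearly harmonic at most locations and scales. On a Laakso space the minimisers can be chosen symmetric, and they then collapse certain pairs of points, called shortcuts. Bate and Wald use this to construct differentiability spaces that are purely PI unrectifiable.

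Section 3 adapts the first half of this argument to arbitrary analytic dimension. It shows that, among $K$ scales, the average distance of an $L$-Lipschitz map from harmonic maps is $O(LK^{-1/p})$, where $p$ depends on the target. The exponents in Theorem 1.1 come from this estimate.

### 1.2. A substitute for symmetry

A general PI space has no symmetries and no given shortcuts. We show instead that harmonic maps flatten. Let $n$ be the largest integer smaller than $s$. In Section 4 we prove that, on most small balls, a space of harmonic functions is close to one of dimension at most $n$, with uniform bounds.

In Section 5 we deduce that the image of a Lipschitz map lies near $n$-planes at most scales. The main difficulty is that the error must be small in absolute terms, while the map itself has size $L$. We follow the logarithm of a volume from scale to scale, and this loses no power of $L$. In Section 6 a counting argument shows that an $s$-dimensional set cannot be this flat.

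### 1.3. Scope

We do not treat spaces that support only Poincaré inequalities with exponent above 2, nor doubling measures that are not ADR. The exponent in (iii) is not claimed to be sharp. There is no analogue for $q=1$, since Laakso spaces embed in $L_1$ [CK2, BW].

## 2. Preliminaries

### 2.1. General notation

Balls are open, and $\operatorname{av}_E$ denotes the $\mu$-average over $E$. The space $X$ is as in Theorem 1.1. In particular $\mu(B(x,r))\sim r^s$ for $0<r<\operatorname{diam}X$.

Constants $C,c$, and those in $\lesssim$ and $\sim$, depend only on $X$ and the target in Theorem 1.1. Further dependence is shown by subscripts. All our maps take values in finite-dimensional normed spaces $Y$, and no constant depends on $\dim Y$.

For an operator $R$ between inner product spaces, $\sigma_1(R)\ge\sigma_2(R)\ge\cdots$ are its singular values. Its trace norm is $\|R\|_{S_1}$ and its Hilbert–Schmidt norm is $\|R\|_{S_2}$.

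Weak tangents of $X$ are $s$-ADR, and their weak tangents are again weak tangents of $X$ [DS, Chapters 8 and 9].

### 2.2. PI spaces and harmonic functions

By [Ch] there are $N\in\mathbb N$ and a linear, local operator
$$u\mapsto\nabla u=(\partial_1u,\dots,\partial_Nu)$$
that obeys the Leibniz rule. For Lipschitz $u$, the Euclidean norm $|\nabla u|$ is comparable almost everywhere to the pointwise Lipschitz constant. The form $\mathcal E(u,v)=\int\langle\nabla u,\nabla v\rangle\,d\mu$ extends to a Dirichlet form on $W^{1,2}(X)$.

For $F:X\to Y$ put $\|\nabla F\|^2=\sum_i\|\partial_iF\|^2$. Testing against functionals shows that $\|\nabla F\|\lesssim L$ almost everywhere if $F$ is $L$-Lipschitz.

A $q$-Poincaré inequality means that
$$\operatorname{av}_B|u-\operatorname{av}_Bu|\lesssim r(\operatorname{av}_{\Lambda B}|\nabla u|^q)^{1/q}$$
for balls $B$ of radius $r$ and a fixed $\Lambda$. If $q>1$, it improves by [KZ, HaK] to
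$$(\operatorname{av}_B|u-\operatorname{av}_Bu|^q)^{1/q}\lesssim r(\operatorname{av}_{\Lambda B}|\nabla u|^{q_0})^{1/q_0}\tag{2.1}$$
for some $1\le q_0<q$. Let $\mathcal M$ be the uncentred maximal operator and $G=(\mathcal M|\nabla u|^{q_0})^{1/q_0}$. For Lipschitz $u$, telescoping (2.1) gives
$$|u(x)-u(y)|\lesssim d(x,y)(G(x)+G(y)),\qquad(\operatorname{av}_{B(x,r)}|u-u(x)|^q)^{1/q}\lesssim rG(x).\tag{2.2}$$

Let $W^{1,2}_0(U)$ be the closure of the Lipschitz functions compactly supported in an open set $U$. A function $h\in W^{1,2}_{\rm loc}(U)$ is *harmonic* if $\mathcal E(h,v)=0$ for all such Lipschitz $v$. A map into $Y$ is harmonic if its composition with each linear functional is. Harmonic functions are continuous, and solutions of the Dirichlet problem obey the maximum principle.

Let $B=B(x,r)$ with $r\le c\operatorname{diam}X$. Then
$$\|v\|_2\lesssim r\|\nabla v\|_2\qquad\text{for }v\in W_0^{1,2}(B).\tag{2.3}$$
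After enlarging $\Lambda\ge2$, every $h$ harmonic on $\Lambda B$ satisfies
$$\operatorname{osc}_Bh\lesssim r(\operatorname{av}_{\Lambda B}|\nabla h|^2)^{1/2},\tag{2.4}$$
$$r(\operatorname{av}_B|\nabla h|^2)^{1/2}\lesssim\operatorname{av}_{\Lambda B}|h-a|\qquad\text{for all }a\in\mathbb R,\tag{2.5}$$
$$\operatorname{osc}_Bh\lesssim\sup_{\Lambda B}h-h(x).\tag{2.6}$$
These are the standard consequences of local boundedness and of the Caccioppoli and Harnack inequalities; see [BM, KS, BB].

Let $\mathcal H(B)$ be the space of square integrable gradients of functions harmonic on $B$, with norm $(\operatorname{av}_B|\cdot|^2)^{1/2}$. The next lemma is P. Li's trace argument [Li1]; compare [CM, Kl].

**Lemma 2.1.** *On every finite-dimensional subspace, the restriction map $\mathcal H(\Lambda^2B)\to\mathcal H(B)$ has Hilbert–Schmidt norm $\lesssim1$.*

*Proof.* Let $\nabla h_1,\dots,\nabla h_m$ be orthonormal, with each $h_i$ vanishing at the centre of $B$. For $y\in\Lambda B$, (2.4) gives
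$$\sum_ih_i(y)^2=\sup_{|a|=1}\Big|\sum_ia_ih_i(y)\Big|^2\lesssim r^2.$$
By (2.5), $\sum_i\operatorname{av}_B|\nabla h_i|^2\lesssim r^{-2}\operatorname{av}_{\Lambda B}\sum_ih_i^2\lesssim1$. ∎

### 2.3. Cubical covers

By [HyK] there are $\delta\in(0,1/2)$ and finitely many systems of nested Borel partitions of $X$ with the following properties.

- A cube $Q$ of generation $k$ has side $\ell(Q)=\delta^k$ and a centre $z_Q$, with $B(z_Q,c\ell(Q))\subseteq Q\subseteq B(z_Q,C\ell(Q))$.
- Every ball of radius $r$ lies in a cube of side $\sim r$ from one of the systems.

Fix one system $\mathcal D=\bigcup_k\mathcal D_k$. Cubes belong to $\mathcal D$ unless stated otherwise. Put
$$B_Q=B(z_Q,2C\ell(Q)),\qquad U_Q=\Lambda^4B_Q,\qquad\widehat U_Q=\Lambda^5B_Q.$$
Each of these balls shrinks when $Q$ is replaced by a descendant, and the balls of one generation have bounded overlap. We only use cubes of side at most a small multiple of $\operatorname{diam}X$, so that (2.3)–(2.6) apply.

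We write $Q^j$ for the cube $j$ generations below $Q$ that contains a $\mu$-random point of $Q$. Uniformly in $Q$,
$$\mathbb P(U_{Q^j}\not\subseteq Q)\to0\quad\text{as }j\to\infty.\tag{2.7}$$
Indeed, for a fixed $j_0$, every cube $P$ has a descendant $P'$, $j_0$ generations below, with $U_{P'}\subseteq P$. This descendant carries a fixed proportion of $\mu(P)$. So the probability in (2.7) decays geometrically.

## 3. Harmonic approximation of Lipschitz maps

For $F:X\to Y$ and a cube $Q$, set
$$\alpha(F,Q)=\inf_H\ \ell(Q)^{-1}\operatorname{av}_{\widehat U_Q}\|F-H\|,$$
where $H$ ranges over harmonic maps $\widehat U_Q\to Y$. This section proves the following estimate.

**Proposition 3.1.** *Assume one of the following.*

*(a) $Y=\ell_q^M$ with $q\ge2$, and $p=q$.*

*(b) $Y=\ell_q^M$ with $1<q<2$, the space $X$ supports a $q$-Poincaré inequality, and $p=2$.*

*(c) $Y$ is a subspace of a superreflexive space $Y_0$, and $p=p(X,Y_0)\ge2$ is large enough.*

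*Then every $L$-Lipschitz $F:X\to Y$, every cube $Q_0$ and every $m\ge1$ satisfy*
$$\sum_{j=0}^{m-1}\mathbb E\,\alpha(F,Q_0^j)\lesssim Lm^{1-1/p}.$$

Throughout the section we rescale so that $\ell(Q_0)=1$ and $\mu(Q_0)=1$. After subtracting $F(z_{Q_0})$ and multiplying by a cut-off, we may assume that $F$ is supported in $2\widehat U_{Q_0}$. This changes $L$ by a bounded factor and does not affect the left side.

### 3.1. Lebesgue space targets

For real $u$, put
$$a_q(u,Q)=\inf_h\ \ell(Q)^{-1}(\operatorname{av}_{\widehat U_Q}|u-h|^q)^{1/q},$$
with $h$ harmonic on $\widehat U_Q$. In the next two lemmas, $u$ is Lipschitz with bounded support, and sums run over cubes of side at most 1.

The first step below is the telescoping argument of [BW]. The passage to $q\ne2$ uses Lipschitz truncation, as in [AC].

**Lemma 3.2.** *For $2\le q<\infty$, we have $\sum_Qa_q(u,Q)^q\mu(Q)\lesssim\int|\nabla u|^q$.*

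*Proof.* Fix any one of the systems of cubes, and consider its generations of side at most a large constant. Let $W_k$ be the closed span of the spaces $W^{1,2}_0(\operatorname{Int}P)$, over cubes $P$ of generation $k$. Then $W_{k+1}\subseteq W_k$. By (2.3), $\|v\|_2\lesssim\delta^k\|\nabla v\|_2$ on $W_k$.

Let $u_k$ minimise the energy on $u+W_k$. It is harmonic in the interior of each cube of generation $k$, and $u-u_k$ is the $\mathcal E$-orthogonal projection of $u$ on $W_k$. The differences $u_{k+1}-u_k\in W_k$ are therefore $\mathcal E$-orthogonal, and
$$\sum_k\|\nabla(u_{k+1}-u_k)\|_2^2\le\|\nabla u\|_2^2.$$
Set $T_ku=\delta^{-k}(u-u_k)$, which is linear in $u$. We have
$$\|T_ku\|_2\lesssim\sum_{j\ge k}\delta^{j-k}\|\nabla(u_{j+1}-u_j)\|_2.$$
Young's inequality and the maximum principle give, respectively,
$$\sum_k\|T_ku\|_2^2\lesssim\|\nabla u\|_2^2,\qquad\|T_ku\|_\infty\lesssim\operatorname{LIP}(u),\tag{3.1}$$
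where $\operatorname{LIP}$ denotes the Lipschitz constant.

Now let $q>2$ and $G=(\mathcal M|\nabla u|^2)^{1/2}$. For $t>0$ the set $\Omega_t=\{G>t\}$ is open and bounded. By (2.2) there is a $Ct$-Lipschitz function $g_t$ equal to $u$ outside $\Omega_t$. It satisfies $\|\nabla(u-g_t)\|_2^2\lesssim\int_{\Omega_t}G^2$. Apply the second estimate in (3.1) to $g_t$ and the first to $u-g_t$. This gives
$$\sum_k\mu\{|T_ku|>Ct\}\lesssim t^{-2}\int_{\{G>t\}}G^2.$$
Integrating against $t^{q-1}dt$ and using the maximal theorem, we obtain
$$\sum_k\|T_ku\|_q^q\lesssim\int G^q\lesssim\int|\nabla u|^q.$$

Finally, each $\widehat U_Q$ lies in the interior of a cube of comparable side from one of the systems. Take the corresponding $u_k$ as the competitor in $a_q(u,Q)$. Bounded overlap completes the proof. ∎

**Lemma 3.3.** *Let $1<q<2$ and suppose that $X$ supports a $q$-Poincaré inequality. Put $Su(x)=(\sum_{Q\ni x}a_q(u,Q)^2)^{1/2}$. Then $\|Su\|_q\lesssim\|\nabla u\|_q$.*

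*Proof.* Take $G$ as in (2.2), and define $\Omega_t$ and $g_t$ as above. We claim that
$$\mu\{Su>2t\}\lesssim t^{-2}\int\min(G,t)^2.\tag{3.2}$$
The right side dominates $\mu(\Omega_t)$, so we may assume $\Omega_t\ne X$. We have $Su\le Sg_t+b$, where
$$b(x)^q=\sum_{Q\ni x}\ell(Q)^{-q}\operatorname{av}_{\widehat U_Q}|u-g_t|^q.$$
Since $a_q\le a_2$, Lemma 3.2 gives $\|Sg_t\|_2^2\lesssim\int\min(G,t)^2$.

Let $\rho(y)=d(y,X\setminus\Omega_t)$. If $y\in\widehat U_Q$ and $Q\not\subseteq\Omega_t$, then $\ell(Q)\gtrsim\rho(y)$. Hence
$$\int_{X\setminus\Omega_t}b^q\lesssim\int_{\Omega_t}\rho^{-q}|u-g_t|^q.$$
Cover $\Omega_t$ by balls $B_i=B(y_i,\rho(y_i)/2)$ with the balls $\frac15B_i$ disjoint. Choose $z_i\notin\Omega_t$ with $d(y_i,z_i)\le2\rho(y_i)$. Then $u(z_i)=g_t(z_i)$ and $G(z_i)\le t$, so (2.2) gives
$$\operatorname{av}_{B_i}|u-g_t|^q\lesssim(t\rho(y_i))^q.$$
Thus $\int_{X\setminus\Omega_t}b^q\lesssim t^q\mu(\Omega_t)$, and (3.2) follows from Chebyshev's inequality.

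Integrate (3.2) against $t^{q-1}dt$. Since $q_0<q<2$, we get $\|Su\|_q\lesssim\|G\|_q\lesssim\|\nabla u\|_q$. ∎

*Proof of Proposition 3.1(a) and (b).* Write $F=(F_1,\dots,F_M)$. Approximating each coordinate separately gives $\alpha(F,Q)^q\le\sum_\nu a_q(F_\nu,Q)^q$. Also, almost everywhere,
$$\sum_\nu|\nabla F_\nu|^q\lesssim\sum_{i\le N}\|\partial_iF\|^q\lesssim L^q.$$
The two lemmas and the triangle inequality in $\ell_{p/q}$ yield
$$\mathbb E\Big(\sum_j\alpha(F,Q_0^j)^p\Big)^{q/p}\lesssim L^q.$$
Hölder's inequality finishes the proof. ∎

### 3.2. Superreflexive targets

Here we prescribe averages on cubes instead of boundary values. For $k\ge0$, let $W_k$ now be the space of $v\in W^{1,2}(X)$ with mean zero on every cube of $\mathcal D_k$. By (2.1), $\|v\|_2\lesssim\delta^k\|\nabla v\|_2$ on $W_k$.

Let $\Pi_ku$ minimise the energy on $u+W_k$. The operators $\Pi_k$ are linear, so they act on $Y$-valued maps. They satisfy $\Pi_j\Pi_k=\Pi_{\min(j,k)}$. For each cube $Q$, fix a function $b_Q$ supported in $Q$, with mean 1 on $Q$ and Lipschitz constant $\lesssim1/\ell(Q)$.

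**Lemma 3.4.** *For every $\Psi\in W^{1,2}(X;Y)$, we have $\|\nabla\Pi_k\Psi\|_2\lesssim\|\nabla\Psi\|_2$.*

*Proof.* Write $\ell=\delta^k$. All cubes in this proof belong to $\mathcal D_k$. Let $\mathcal P$ be the orthogonal projection of $L^2(\mu;\mathbb R^N)$ on $\nabla W_k$. Then $\nabla\Pi_ku=(I-\mathcal P)\nabla u$. We first show that $\mathcal P$ has exponential decay, as in [MP].

Let $w>0$ be bounded, with $\operatorname{LIP}(\log w)\le\gamma/\ell$ for a small $\gamma>0$. Suppose $\mathcal P\zeta=\nabla v$ with $v\in W_k$. The function
$$\tilde v=wv-\sum_Q\operatorname{av}_Q(wv)\,b_Q$$
lies in $W_k$. Since $\operatorname{av}_Qv=0$, we have $|\operatorname{av}_Q(wv)|\lesssim\gamma w(z_Q)\operatorname{av}_Q|v|$. Therefore $\nabla\tilde v=w\nabla v+e$, where
$$\int w^{-1}|e|^2\lesssim\gamma^2\ell^{-2}\int wv^2\lesssim\gamma^2\int w|\nabla v|^2.$$
For small $\gamma$, the identity $\int\langle\nabla v-\zeta,\nabla\tilde v\rangle=0$ now gives $\int w|\nabla v|^2\lesssim\int w|\zeta|^2$. Taking $w=\exp(\gamma\min\{d(\cdot,Q),d(Q,Q')\}/\ell)$, we obtain
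$$\|1_{Q'}(I-\mathcal P)1_Q\|_{L^2\to L^2}\lesssim e^{-\gamma d(Q,Q')/2\ell}.\tag{3.3}$$

Take a partition of unity $(\chi_P)$ subordinate to $(B_P)$, with Lipschitz constants $\lesssim1/\ell$. Set
$$\phi_P=\chi_P+b_P-\sum_Q(\operatorname{av}_Q\chi_P)\,b_Q.$$
Then $\sum_P\phi_P=1$, and $\phi_P$ has mean 1 on $P$ and mean 0 on the other cubes. Thus $\widetilde\Psi=\sum_P(\operatorname{av}_P\Psi)\phi_P$ satisfies $\Pi_k\widetilde\Psi=\Pi_k\Psi$.

On a cube $Q$, the field $\nabla\widetilde\Psi$ is a sum of boundedly many terms $(\operatorname{av}_P\Psi-\operatorname{av}_Q\Psi)\nabla\phi_P$. The scalar Poincaré inequality, applied with a norming functional, gives
$$\|\operatorname{av}_P\Psi-\operatorname{av}_Q\Psi\|\lesssim\ell(\operatorname{av}_{CB_Q}\|\nabla\Psi\|^2)^{1/2}.$$
Apply (3.3) to each scalar field $1_Q\nabla\phi_P$. We obtain
$$\|\nabla\Pi_k\Psi\|_{L^2(Q')}\lesssim\sum_Qe^{-\gamma d(Q,Q')/2\ell}\|\nabla\Psi\|_{L^2(CB_Q)}.$$
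Schur's test concludes the proof. ∎

*Proof of Proposition 3.1(c).* We use a theorem of James [Ja]. Given a superreflexive space and $\beta\ge1$, there are $p,C<\infty$ such that every finite sequence in the space with basis constant at most $\beta$ satisfies
$$\Big(\sum_j\|x_j\|^p\Big)^{1/p}\le C\Big\|\sum_jx_j\Big\|.$$

Put $d_0=\Pi_0F$ and $d_j=(\Pi_j-\Pi_{j-1})F$ for $j\ge1$. By Lemma 3.4, the nonzero fields $\nabla d_j$ have bounded basis constant in the superreflexive space $L^2(\mu;Y_0^N)$. Hence
$$\sum_j\|\nabla d_j\|_2^p\lesssim L^p.\tag{3.4}$$

For $j\ge1$ the map $d_j$ has mean zero on the cubes of $\mathcal D_{j-1}$. The Poincaré inequality extends to $Y$-valued maps, by telescoping averages over descendants and choosing a norming functional for each difference. So
$$\|F-\Pi_kF\|_{L^1(\widehat U_{Q_0})}\lesssim\sum_{j>k}\delta^j\|\nabla d_j\|_2.$$

Since $d_j$ is $\mathcal E$-orthogonal to $W_j$, we have $\mathcal E(d_j,v)=\int f_jv$ for Lipschitz $v$ with bounded support. Here $f_j=\mathcal E(d_j,b_P)/\mu(P)$ on $P\in\mathcal D_j$, so $\|f_j\|_2\lesssim\delta^{-j}\|\nabla d_j\|_2$. The sum $f=\sum_{j\le k}f_j$ is constant on the cubes of $\mathcal D_k$.

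Fix $Q\in\mathcal D_k$. For each of the boundedly many $P\in\mathcal D_k$ that meet $\widehat U_Q$, let $g_P\in W_0^{1,2}(\widehat U_Q)$ solve $\mathcal E(g_P,v)=\int_Pv$ for all $v\in W_0^{1,2}(\widehat U_Q)$. By (2.3), $\operatorname{av}_{\widehat U_Q}|g_P|\lesssim\delta^{2k}$. The map $\Pi_kF-\sum_Pf|_P\,g_P$ is harmonic on $\widehat U_Q$. Using it as a competitor gives
$$\mathbb E\,\alpha(F,Q_0^k)\lesssim\delta^{-k}\|F-\Pi_kF\|_{L^1(\widehat U_{Q_0})}+\delta^k\|f\|_2\lesssim\sum_j\delta^{|j-k|}\|\nabla d_j\|_2.$$
Now combine (3.4) with the inequalities of Young and Hölder. ∎

## 4. Harmonic functions at small scales

This section does not involve the target. Recall that $n$ is the largest integer smaller than $s$. Write $\mathcal H_Q=\mathcal H(U_Q)$.

**Proposition 4.1.** *Let $0<\theta<1$. For all sufficiently large $J$, every cube $Q$ and every finite-dimensional subspace $V\subseteq\mathcal H_Q$, the random restriction operator $R:V\to\mathcal H_{Q^J}$ satisfies*
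$$\mathbb E\|R\|_{S_1}\le C,\qquad\mathbb P(\sigma_{n+1}(R)>\theta)\le\theta.$$
*The constant $C$ is independent of $\theta$ and $J$.*

We first exclude $n+1$ harmonic functions with evenly spread energy. Related blow-up arguments appear in work of G. C. David on Lipschitz quotients [Da] and of Hino on martingale dimension [Hi].

**Lemma 4.2.** *There is $J_0$ with the following property. No cube $P$ admits a harmonic map $\varphi:B_P\to\mathbb R^{n+1}$ such that*
$$\tfrac12\le\operatorname{av}_{P'}|\nabla\langle v,\varphi\rangle|^2\le4$$
*for all unit vectors $v$ and all cubes $P'$ lying $J_0$ generations below $P$.*

*Proof.* Suppose such maps exist for arbitrarily large $J_0$. Put $\ell=\ell(P)$ and $t=\delta^{J_0}\ell$. If $\rho\ge Ct$ and $B(x,2\rho)\subseteq P$, then $\operatorname{av}_{B(x,\rho)}|\nabla\langle v,\varphi\rangle|^2\sim1$. By (2.4)–(2.6), for $x,y\in B(z_P,c\ell)$ and $Ct\le\rho\le c\ell$,
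$$|\varphi(x)-\varphi(y)|\le C(d(x,y)+t),\qquad\sup_{B(x,\rho)}\langle v,\varphi-\varphi(x)\rangle\ge c\rho.$$

Divide $d$ and $\varphi-\varphi(z_P)$ by $\sqrt{t\ell}$, and pass to a subsequential limit as $J_0\to\infty$. We obtain a weak tangent $Z$ and a $C$-Lipschitz map $\varphi:Z\to\mathbb R^{n+1}$. For all $z\in Z$, $\rho>0$ and unit $v$, there is $z'$ with
$$d(z,z')\le\rho,\qquad\langle v,\varphi(z')-\varphi(z)\rangle\ge c\rho.$$

Given $w\in\mathbb R^{n+1}$, put $D=|w-\varphi(z)|$. Apply the last property in the direction of $w-\varphi(z)$, with $\rho=cD/C^2$. Then $|w-\varphi(z')|^2\le(1-c^2/C^2)D^2$. Iterating, we find $z^*$ with
$$\varphi(z^*)=w,\qquad d(z,z^*)\le C'|w-\varphi(z)|.\tag{4.1}$$
In particular $\varphi$ is onto, so $n+1\le s$. By the definition of $n$, this forces $s=n+1$.

By Eilenberg's inequality [Fe, 2.10.25], almost every fibre of $\varphi$ is locally finite. Let $E_i$ be the set of $z\in Z$ that have no other point of their fibre within distance $1/i$. The sets $\varphi(E_i)$ cover almost all of $\mathbb R^s$. So some $E_i$ has positive outer $s$-dimensional Hausdorff measure.

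Let $z\in E_i$ and $d(y,z)\le c/i$. Apply (4.1) at $y$ with $w=\varphi(z)$. The resulting point lies in the fibre of $z$ and within distance $1/i$ of $z$, so it equals $z$. Hence
$$d(y,z)\le C'|\varphi(y)-\varphi(z)|.$$

Blow up $Z$ and $\varphi$ at a density point of $\overline{E_i}$. The limit map is biLipschitz by the last inequality, and it is onto by (4.1). Thus $X$ has a weak tangent biLipschitz to $\mathbb R^s$, a contradiction. ∎

*Proof of Proposition 4.1.* Take $J$ so large that $U_{Q^J}\subseteq B_Q$. Factor $R$ through $\mathcal H(\Lambda^2B_Q)$. By Lemma 2.1, the first factor has bounded Hilbert–Schmidt norm. By bounded overlap and Lemma 2.1 again, the square of the Hilbert–Schmidt norm of the second factor has bounded expectation. This proves $\mathbb E\|R\|_{S_1}\le C$.

For a cube $P\subseteq Q$, define a positive semidefinite operator $A_P$ on $V$ by $\langle A_Pv,v\rangle=\operatorname{av}_P|v|^2$. Then $A_j:=A_{Q^j}$ is a martingale. Restriction from $V$ to $\mathcal H(B_Q)$ has bounded trace norm, by two applications of Lemma 2.1. Hence $\sigma_i(A_0)\lesssim i^{-2}$.

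The function
$$\tau_m(A)=\sum_{i>m}\sigma_i(A)=\min\{\operatorname{tr}(A|_W):\operatorname{codim}W\le m\}$$
is concave on positive semidefinite operators. Therefore, for all $j$ and $m\ge1$,
$$\mathbb E\,\tau_m(A_j)\lesssim1/m.\tag{4.2}$$

Fix $t>0$. We claim that
$$\sum_{i\ge0}\mathbb P(\sigma_{n+1}(A_{iJ_0})\ge t)\lesssim1/t.\tag{4.3}$$
Put $\psi(A)=\log\det(I+A/t)$, so that $\psi\ge0$ and $\psi(A_0)\lesssim1/t$. Given a cube $P$, let $P'=P^{J_0}$, and let $\beta_1,\beta_2,\dots$ be the eigenvalues of $(t+A_P)^{-1}(t+A_{P'})$. Since $\mathbb EA_{P'}=A_P$,
$$\psi(A_P)-\mathbb E\psi(A_{P'})=\mathbb E\sum_i(\beta_i-1-\log\beta_i)\ge0.\tag{4.4}$$

Suppose that $\sigma_{n+1}(A_P)\ge t$ and that every $\beta_i$ lies in $[3/4,2]$ for every $P'$. On the span of the top $n+1$ eigenvectors of $A_P$, we then have $\frac12A_P\le A_{P'}\le4A_P$ as quadratic forms. An $A_P$-orthonormal basis of this span contradicts Lemma 4.2.

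Each $P'$ has probability at least $c\delta^{sJ_0}$. So (4.4) is bounded below by a positive constant whenever $\sigma_{n+1}(A_P)\ge t$. Summing (4.4) along the martingale proves (4.3).

Let $\gamma>0$ be small, and take $m=\lceil\gamma^{-2}\rceil$ and $t=\gamma/m$. By (4.3), there is $j\le j(\gamma)$ with $\mathbb P(\sigma_{n+1}(A_j)\ge t)\le\gamma$. Together with (4.2), this shows that, with probability at least $1-C\gamma$,
$$\tau_n(A_j)\le m\,\sigma_{n+1}(A_j)+\tau_m(A_j)\le2\gamma.$$

For each cube $P=Q^j$ where this holds, choose $W_P\subseteq V$ of codimension at most $n$ with $\operatorname{tr}(A_P|_{W_P})\le2\gamma$. We have $\sigma_{n+1}(R)\le\|R|_{W_P}\|_{S_2}$. For $J>j$, bounded overlap gives
$$\mathbb E\big[\,1_{\{U_{Q^J}\subseteq P\}}\,\|R|_{W_P}\|_{S_2}^2\ \big|\ Q^j=P\,\big]\lesssim\gamma.$$
It follows that
$$\mathbb P(\sigma_{n+1}(R)>\theta)\le C\gamma+C\gamma\theta^{-2}+\mathbb P(U_{Q^J}\not\subseteq Q^j).$$
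Choose $\gamma$ small, and then $J$ large using (2.7). ∎

## 5. Flatness of Lipschitz maps

We now combine the two previous sections. Fix a cube $Q_0$ and $J\in\mathbb N$. For a $\mu$-random point $x\in Q_0$, write
$$Q_k=Q_0^{kJ},\qquad\lambda=\delta^{-J},\qquad r_k=\ell(Q_k)=\lambda^{-k}r_0.$$

**Proposition 5.1.** *There is a constant $C_0$ such that the following holds for every $\eta>0$ and all sufficiently large $J$. Let $F$, $L>0$ and $p$ be as in Proposition 3.1, and let $K\ge1$. Then there are affine subspaces $E_Q\subseteq Y$ of dimension at most $n$ such that*
$$\mathbb E\,\#\{1\le k\le K:\operatorname{dist}(F(x),E_{Q_k})>C_0r_{k+1}\}\le\eta K+C_JLK^{1-1/p}.$$

*Proof.* Let $\theta\in(0,1/8)$, to be fixed below, and take $J$ as in Proposition 4.1. For each cube $Q$, choose a harmonic map $H_Q$ that attains $\alpha(F,Q)$ up to an error $L/K$. Put
$$H_k=H_{Q_k},\qquad\alpha_k=r_k^{-1}\operatorname{av}_{\widehat U_{Q_k}}\|F-H_k\|.$$
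By Proposition 3.1,
$$\sum_{k=0}^K\mathbb E\alpha_k\le C_JLK^{1-1/p}.\tag{5.1}$$

*Step 1: the linearised maps.* Define $T_k,S_k:Y^*\to\mathcal H_{Q_k}$ by
$$T_k\xi=\lambda\nabla\langle\xi,H_k\rangle,\qquad S_k\xi=\lambda\nabla\langle\xi,H_{k-1}\rangle,\qquad S_0=0.$$
Then $S_{k+1}=R_{k+1}T_k$, where $R_{k+1}$ is restriction from $T_k(Y^*)$ to $\mathcal H_{Q_{k+1}}$.

Let $e_k=\|T_k-S_k\|$, which depends only on $Q_k$. By (2.5), $e_0\le C_J(L+\alpha_0)$ and $e_k\le C_J(\alpha_k+\alpha_{k-1})$ for $k\ge1$. So (5.1) also holds with $e_k$ in place of $\alpha_k$.

*Step 2: volumes.* For an operator $S$ from $Y^*$ to an inner product space, set
$$v_0(S)=1,\qquad v_j(S)=\max_{\|\xi_i\|\le1}|S\xi_1\wedge\dots\wedge S\xi_j|,\qquad\Phi(S)=\max_{j\ge0}v_j(S).$$
Let $j_k$ be the least index with $v_{j_k}(S_k)=\Phi(S_k)$. Expanding the wedge product gives
$$v_j(T_k)\le\sum_{i=0}^j\binom ji e_k^i\,v_{j-i}(S_k)\le(1+e_k)^j\Phi(S_k).$$
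An operator multiplies $j$-dimensional volumes by at most the product of its top $j$ singular values. Hence
$$\Phi(S_{k+1})\le\Phi(S_k)\prod_{i\le j_{k+1}}(1+e_k)\sigma_i(R_{k+1}).$$

Let $I_k$ be the indicator of the event that $j_{k+1}>n$, $e_k\le1$ and $\sigma_{n+1}(R_{k+1})\le\theta$. On this event, the factor with $i=n+1$ is at most $2\theta$. Using $\log t\le t$ for the other factors, we get
$$\log\Phi(S_{k+1})-\log\Phi(S_k)\le(1+e_k)\|R_{k+1}\|_{S_1}-I_k\log\frac1{2\theta}.$$

Sum over $0\le k<K$, noting that $\Phi(S_0)=1\le\Phi(S_K)$. Take expectations, and apply Proposition 4.1 conditionally on $Q_k$. This gives
$$\log\frac1{2\theta}\sum_k\mathbb EI_k\le C\sum_k(1+\mathbb Ee_k).$$
Since $\mathbb P(e_k>1)\le\mathbb Ee_k$, we conclude that
$$\mathbb E\,\#\{1\le k\le K:j_k>n\}\le\Big(\frac{C}{\log(1/2\theta)}+\theta\Big)K+C_JLK^{1-1/p}.\tag{5.2}$$
Fix $\theta$ so that the bracket is at most $\eta$.

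*Step 3: the planes.* Suppose $j=j_k\le n$. Let $\xi_1,\dots,\xi_j$ attain $v_j(S_k)$, and let $W$ be the span of their images under $S_k$. For $\|\xi\|\le1$,
$$\operatorname{dist}(S_k\xi,W)\le v_{j+1}(S_k)/v_j(S_k)\le1.$$

Choose an orthonormal basis $\nabla w_1,\dots,\nabla w_j$ of $W$. Define $y_i\in Y$ by $\langle\xi,y_i\rangle=\lambda^{-1}\langle S_k\xi,\nabla w_i\rangle$. The harmonic map $H'=H_{k-1}-\sum_iw_iy_i$ satisfies
$$\operatorname{av}_{U_{Q_k}}|\nabla\langle\xi,H'\rangle|^2\le\lambda^{-2}\qquad\text{for }\|\xi\|\le1.$$
By (2.4), $\operatorname{diam}H'(Q_k)\le Cr_k/\lambda=Cr_{k+1}$. Thus $H_{k-1}(Q_k)$ lies within $Cr_{k+1}$ of
$$E_{Q_k}:=H'(z_{Q_k})+\operatorname{span}(y_1,\dots,y_j).$$
These choices depend only on $Q_k$. If $j_k>n$, let $E_{Q_k}$ be any point.

Finally, Markov's inequality gives
$$\mathbb P(\|F(x)-H_{k-1}(x)\|>r_{k+1})\le C\lambda^2\,\mathbb E\alpha_{k-1}.$$
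The proposition follows from (5.1) and (5.2), with $C_0=C+1$. ∎

## 6. Distortion of nets

*Proof of Theorem 1.1.* The net $\mathcal N$ has at most $C\epsilon^{-s}$ points. By [GKL], a doubling metric space with $m$ points embeds in $L_q$ with distortion $\lesssim(\log m)^{1/\max(q,2)}$. This gives the upper bounds.

For the lower bounds, we may assume that $\epsilon$ is small. Let $\mathcal N$ be a net of $B=B(x_0,R)$, and let $f$ be a noncontracting, $D$-Lipschitz map from $\mathcal N$ to the target. At the cost of a factor 2, we may assume that $f$ takes values in a finite-dimensional space $Y$ as in Proposition 3.1.

Lipschitz maps from a doubling subset to a Banach space extend with a loss depending only on the doubling constant [LeN]. So $f$ has an $L$-Lipschitz extension $F:X\to Y$, with $L=CD\ge1$. It satisfies
$$\|F(x)-F(y)\|\ge d(x,y)-4L\epsilon R\qquad\text{for }x,y\in B.\tag{6.1}$$

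Choose a cube $Q_0\subseteq B$ with $\ell(Q_0)\sim R$. Apply Proposition 5.1 with
$$\eta=\frac{s-n}{8s},\qquad K=\Big\lfloor\frac{\log(1/\epsilon)}{2\log\lambda}\Big\rfloor.$$
Here $J$ is a large constant, to be fixed below independently of $\epsilon$ and $f$. We show that
$$L\le K\quad\text{and}\quad C_JLK^{-1/p}\le\eta\tag{6.2}$$
cannot both hold when $\epsilon$ is small. This gives $D\gtrsim K^{1/p}$, as required.

Assume (6.2). For small $\epsilon$ we then have $L\epsilon R\le r_{K+1}$. Call $k\in\{1,\dots,K\}$ *good* for $x$ if $\operatorname{dist}(F(x),E_{Q_k(x)})\le C_0r_{k+1}$, and *bad* otherwise. Let $\Gamma\subseteq Q_0$ be the set of points with at most $4\eta K$ bad indices. By Proposition 5.1 and Markov's inequality, $\mu(\Gamma)\ge\mu(Q_0)/2$. Hence
$$\#\{Q_{K+1}(x):x\in\Gamma\}\gtrsim\lambda^{s(K+1)}.\tag{6.3}$$

We bound the same number from above. For each cube $Q$ of side $r_k$, fix a maximal $r_{k+1}$-separated subset of $E_Q$. When $k$ is good for $x$, choose a point $y_k$ of this subset, for $Q=Q_k(x)$, with
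$$\|F(x)-y_k\|\le(C_0+1)r_{k+1}.$$

There are at most $2^K$ possible sets $\{k_1<k_2<\cdots\}$ of good indices. Fix one, and reveal the cubes $Q_k$ and the points $y_k$ in increasing order of $k$. In the following counts, $C$ is independent of $J$.

- There are at most $C\lambda^s$ choices for $Q_1$. There are equally many for $Q_{k+1}$, given $Q_k$, when $k$ is bad.
- The point $y_{k_1}$ lies within $CLr_0$ of $F(z_{Q_0})$. It belongs to a known $r_{k_1+1}$-separated subset of an affine space of dimension at most $n$. So it has at most $(CL\lambda^{k_1+1})^n$ possible values.
- For $i>1$, the point $y_{k_i}$ lies within $Cr_{k_{i-1}+1}$ of $y_{k_{i-1}}$. So it has at most $(C\lambda^{k_i-k_{i-1}})^n$ possible values.
- When $k$ is good, (6.1) shows that $y_k$ confines $x$ to a set of diameter at most $Cr_{k+1}$. This leaves at most $C$ choices for $Q_{k+1}$.

Multiplying these counts gives
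$$\#\{Q_{K+1}(x):x\in\Gamma\}\le C^K\lambda^{s+4\eta sK}(L\lambda^{K+1})^n.$$
Since $4\eta s=(s-n)/2$, comparison with (6.3) yields
$$\lambda^{(s-n)K/2}\le C_1^K(L\lambda)^n,$$
with $C_1$ independent of $J$. Fix $J$ so large that $\lambda^{(s-n)/2}\ge2C_1$. Then $2^K\le(K\lambda)^n$, which is false for large $K$. ∎

*Proof of Corollary 1.2.* Suppose some weak tangent of $X$ is biLipschitz to a Euclidean space. For each fixed $\epsilon$, the $\epsilon$-nets of balls sufficiently close to its unit ball embed in $\ell_2$ with distortion independent of $\epsilon$. So $D$ is bounded.

Otherwise Theorem 1.1(i) gives $D(\epsilon)\sim\sqrt{\log(1/\epsilon)}$. Take $\epsilon=e^{-1/t}$. On an $\epsilon$-net, the ratio $d^{1-t}/d$ varies by a factor of at most $(2/\epsilon)^t\le2e$. Hence $c_{\ell_2}(X,d^{1-t})\gtrsim D(e^{-1/t})\sim t^{-1/2}$. ∎
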